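\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\title[The Fundamental Gap for Large $p$]
{The Sharp Fundamental Gap of the Dirichlet $p$-Laplacian for Large $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $p_0$ such that
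\[
\Gamma_p(\Omega,V)\geq(p-1)(2^p-1)\Big(\frac{\pi_p}{D}\Big)^p
\]
for all $p\geq p_0$, all dimensions $N$, all convex domains
$\Omega\subset\R^N$ of diameter $D$, and all convex potentials $V$.
Equality holds only for a constant potential on an interval. Up to an
absolute factor, the inequality holds for every $p\geq2$.

We also find the leading term of the optimal diameter-normalized gap in each
dimension:
\[
\G_{p,N}\sim\gamma^{N-1}\,p\,4^p\qquad\text{as }p\to\infty,
\]
where $\gamma\approx1.65$ is given by a one-dimensional variational problem.
Convex potentials do not lower this term, and the ball attains it.

The proofs rest on a gap estimate in terms of the second eigenvalue, a
Brunn--Minkowski argument that bounds the gap below by a part of the energy
of a second eigenfunction, and an optimal transport estimate for that part.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

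On a convex domain $\Omega\subset\R^N$ of diameter $D$, the first two
Dirichlet eigenvalues of $-\Delta+V$ with $V$ convex differ by at least
$3\pi^2/D^2$, which is the gap of an interval of length $D$ without
potential. Lavine \cite{La} proved this for $N=1$, and Andrews and
Clutterbuck \cite{AC} proved it in all dimensions. For $V\equiv0$ and
$N\geq2$, Amato, Bucur, and Fragal\`a \cite{ABF} showed that the inequality
is strict and estimated the excess.

We ask whether the interval is still extremal for the $p$-Laplacian. Let
$\Omega\subset\R^N$ be a bounded convex domain of diameter $D$, let
$V\in C(\overline\Omega)$ be convex, and consider
\begin{equation}\label{eq:problem}
-\Delta_pu+V|u|^{p-2}u=\lambda|u|^{p-2}u\quad\text{in }\Omega,
\qquad u=0\quad\text{on }\partial\Omega.
\end{equation}
Set $\mathcal E_V(u):=\int(|\nabla u|^p+V|u|^p)\,dx$. The variational
eigenvalue $\lambda_{k,p}(\Omega,V)$ is the infimum of $\max\mathcal E_V$
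over the compact symmetric subsets of
$\{u\in W_0^{1,p}(\Omega):\|u\|_p=1\}$ of Krasnosel'ski\u{\i} genus at
least $k$. We write
\[
\Gamma_p(\Omega,V):=\lambda_{2,p}(\Omega,V)-\lambda_{1,p}(\Omega,V),
\qquad \pi_p:=\frac{2\pi}{p\sin(\pi/p)}.
\]

\subsection{The sharp gap inequality for large exponents}

Chen and Hauer \cite[Theorem~1.1]{CH} proved that, for $N=1$ and every
$p>1$,
\begin{equation}\label{eq:sharp}
\Gamma_p(\Omega,V)\geq(p-1)(2^p-1)\Big(\frac{\pi_p}{D}\Big)^p,
\end{equation}
with equality exactly for constant $V$. For $N\geq2$ they showed that
\eqref{eq:sharp} fails when $1<p<2$. For $p\geq2$, extending work of
Yessirkegenov and Zhangirbayev \cite{YZ1}, they obtained in
\cite[Theorem~1.7]{CH}
\begin{equation}\label{eq:known}
\Gamma_p(\Omega,V)\geq\mathfrak c_p(p-1)\Big(\frac{\pi_p}{D}\Big)^p,
\qquad\text{where } 2^{2-p}\leq\mathfrak c_p\leq(p-1)2^{2-p}.
\end{equation}
This falls short of \eqref{eq:sharp} by a factor of about $4^p$. The later
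estimate in \cite{YZ2} also treats $p<2$, but has a smaller constant for
$p\geq2$. The method of \cite{AC} is not available, since the natural
analogue of its two-point estimate is false for $p\neq2$ and $N\geq2$
\cite{Ch}. Our first result extends \eqref{eq:sharp} to all dimensions when
$p$ is large.

\begin{theorem}\label{thm:sharp}
There is an absolute constant $p_0$ such that \eqref{eq:sharp} holds for
every $p\geq p_0$, every $N\geq1$, every bounded convex domain
$\Omega\subset\R^N$, and every convex $V\in C(\overline\Omega)$. If
$N\geq2$, it holds with an additional factor $3/2$ on the right-hand side.
In particular, equality occurs if and only if $N=1$ and $V$ is constant.
\end{theorem}

\subsection{The optimal constant in each dimension}

Define
\[
\G_{p,N}:=\inf_\Omega\diam(\Omega)^p\,\Gamma_p(\Omega,0),
\qquad
\G^*_{p,N}:=\inf_{\Omega,V}\diam(\Omega)^p\,\Gamma_p(\Omega,V),
\]
where $\Omega\subset\R^N$ and $V$ are as above. Thus
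$\G_{p,1}=(p-1)(2^p-1)\pi_p^p\sim p\,4^p$ as $p\to\infty$. By
\cite[Theorem~1.5]{CH}, $\G_{p,N}^{1/p}\to4$ for fixed $N$. That limit is
derived by compactness from the asymptotics of $\lambda_{k,p}^{1/p}$ (see
\cite{JL}). It determines $\G_{p,N}$ up to a factor $e^{o(p)}$, and so does
not decide whether $\G_{p,N}\geq\G_{p,1}$.

The missing factor is governed by the number $\gamma$ defined by
\begin{equation}\label{eq:gamma}
\log\gamma:=\max\Big\{\frac12\int_0^2\log Y:\ 0<Y\in H^1(0,2),\ Y(1)=1,\
\int_0^2(Y')^2\leq\frac12Y(2)^2\Big\}.
\end{equation}
We prove that $\gamma>3/2$ in Lemma~\ref{lem:profile}. Solving the
Euler--Lagrange equation numerically gives $\gamma\approx1.65$; this value
is not used in the proofs.

\begin{theorem}\label{thm:asymptotics}
\begin{enumerate}
\item[\rm(i)] There are numbers $\varepsilon_p$, depending only on $p$ and
tending to $0$ as $p\to\infty$, such that for all $p>2$ and $N\geq1$,
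\[
\G^*_{p,N}\geq(1-\varepsilon_p)\min\{\gamma^{N-1},p\}\,p\,4^p.
\]
\item[\rm(ii)] For every $N\geq1$, if $B\subset\R^N$ is a ball of diameter
one, then
\[
\lim_{p\to\infty}\frac{\G^*_{p,N}}{p\,4^p}
=\lim_{p\to\infty}\frac{\G_{p,N}}{p\,4^p}
=\lim_{p\to\infty}\frac{\Gamma_p(B,0)}{p\,4^p}=\gamma^{N-1}.
\]
\end{enumerate}
\end{theorem}

Each additional dimension therefore multiplies the optimal gap by
$\gamma$ in the limit, and the ball is asymptotically optimal. As
$p\downarrow2$, by contrast, the minimizing domains collapse
\cite[Theorems~1.3 and~1.4]{CH}.

\subsection{Gap estimates for the remaining exponents}

For $V\equiv0$, \cite[Corollary~1.9]{CH} bounds the gap below by a multiple
of $\lambda_{1,p}^{(p-2)/p}D^{-2}$. We need a version with potentials, in
which the eigenvalue is measured from $\min V$. Its proof adapts the
combination of a Hardy inequality and an $L^1$-Poincar\'e inequality used in
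\cite[Section~6]{CH}.

\begin{theorem}\label{thm:high}
If $p>2$ and $N\geq2$, then for all $\Omega$ and $V$ as above,
\[
\Gamma_p(\Omega,V)\geq\frac1{384\,p^5D^2}
\Big(\lambda_{2,p}(\Omega,V)-\min_{\overline\Omega}V\Big)^{\frac{p-2}p}.
\]
\end{theorem}

\begin{corollary}\label{cor:all}
\begin{enumerate}
\item[\rm(i)] There is an absolute constant $c>0$ such that
$\G^*_{p,N}\geq c\,\G_{p,1}$ for all $p\geq2$ and $N\geq1$.
\item[\rm(ii)] For every $p_1>2$ there is $N_1$ such that \eqref{eq:sharp}
holds for all $p\geq p_1$ and $N\geq N_1$.
\end{enumerate}
\end{corollary}

We expect \eqref{eq:sharp} to hold for every $p\geq2$ and every $N$. We do
not prove it for $2<p<p_0$ outside the range of
Corollary~\ref{cor:all}(ii). We have not computed $p_0$, and the value
produced by our argument is very large.

\subsection{Structure of the proof of Theorem~\ref{thm:asymptotics}}

Normalize $D=4$ and $\min V=0$, so that the expected gap is
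$p\gamma^{N-1}$.

\smallskip\noindent\textbf{Step 1: reduction to low energy.}
By Theorem~\ref{thm:high} we may assume $\lambda_{2,p}\leq p^8$. Then
$N=O(\log p)$, and the two nodal parts of a second eigenfunction are almost
$1$-Lipschitz. Their masses concentrate on two \emph{peak sets} $S_\pm$,
and each point of $S_+$ is at distance almost $2$ from each point of $S_-$.

\smallskip\noindent\textbf{Step 2: subtracting the first eigenvalue.}
The first eigenvalue may still be much larger than $p\gamma^{N-1}$, so it
cannot be ignored. We remove the \emph{longitudinal energy}, which lies near
the lines joining $S_+$ to $S_-$, by enlarging the domain and lowering the
potential near the ends of these lines. The Brunn--Minkowski inequality then
gives a test function located midway between the peaks, where the changes
have no effect. Hence the gap dominates the longitudinal energy.

\smallskip\noindent\textbf{Step 3: the longitudinal energy.}
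We integrate the gradient along curves built from Brenier maps. On average,
the curves have total length at most the diameter, while they spread
transversally according to the maximizer in \eqref{eq:gamma}. This produces
the factor $\gamma^{N-1}$.

\smallskip\noindent\textbf{Step 4: the ball.}
The same maximizer gives a test function on a half ball with matching
energy.

\smallskip
Section~\ref{sec:high} proves Theorem~\ref{thm:high}.
Sections~\ref{sec:geometry}--\ref{sec:ball} carry out the four steps. The
appendix contains the viscosity and transport tools.

\section{A Gap Estimate with Convex Potentials}\label{sec:high}

In Sections~\ref{sec:high}--\ref{sec:transport} we assume $p>2$, $N\geq2$,
and $\min V=0$. We write $n:=N-1$, $\lambda_k:=\lambda_{k,p}(\Omega,V)$,
and $\Gamma:=\lambda_2-\lambda_1$.

Eigenfunctions of \eqref{eq:problem} belong to
$C(\overline\Omega)\cap C^1(\Omega)$ by the standard regularity theory (see
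\cite{To} for the gradient). The positive first eigenfunction $u_1$ is $C^2$
where $\nabla u_1\neq0$, and it is log-concave \cite[Theorem~1.6]{CH}. The
number $\lambda_2>\lambda_1$ is an eigenvalue whose eigenfunctions change
sign \cite{CR}. Fix one of them, and let $u_+,u_-\geq0$ be its positive and
negative parts, normalized separately and extended by zero. Testing the
equation with $u_\pm$ gives
\[
\|u_\pm\|_p=1,\qquad\mathcal E_V(u_\pm)=\lambda_2.
\]
Set $\Omega_\pm:=\{u_\pm>0\}$ and $u:=u_+-u_-$.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:high}}]
By scaling, let $D=1$. The one-dimensional Poincar\'e inequality gives
$\lambda_2\geq1$, so we may assume $\Gamma\leq\lambda_2/(10p)$. Set
$q:=(\lambda_1-V)_+$.

\smallskip\noindent\textbf{Step 1: the $q$-mass of the nodal parts.}
Contract $u_\pm$ by the factor $\tau:=1-1/p$ towards a minimum point of
$V$. The resulting function belongs to $W_0^{1,p}(\Omega)$, and convexity
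of $V$ gives
\[
\lambda_1\leq\tau^{-p}\|\nabla u_\pm\|_p^p+\tau\int Vu_\pm^p
\leq4\|\nabla u_\pm\|_p^p+\tau\lambda_2.
\]
Thus $4\|\nabla u_\pm\|_p^p\geq\lambda_2/p-\Gamma$, and
\begin{equation}\label{eq:qmass}
\int q\,u_\pm^p\geq\lambda_1-\int Vu_\pm^p
=\|\nabla u_\pm\|_p^p-\Gamma\geq\frac{\lambda_2}{8p}.
\end{equation}

\smallskip\noindent\textbf{Step 2: a weighted Hardy estimate.}
Let $v:=-\log u_1$ and $X:=\nabla v$. Let $w$ be either of the compactly
supported Lipschitz functions $w_\pm:=(u_\pm-\epsilon)_+$, and put
$\xi:=-\nabla w/w$ on $\{w>0\}$. In this proof, $o(1)$ refers to
$\epsilon\downarrow0$. Testing the equation of $u_1$ with $w^p/u_1^{p-1}$
gives
\begin{equation}\label{eq:picone}
\Gamma+o(1)=\int\big(|\xi|^p-p|X|^{p-2}X\cdot\xi+(p-1)|X|^p\big)w^p
\geq\frac p2\int|X|^{p-2}|\xi-X|^2w^p,
\end{equation}
where the inequality follows from the convexity of $s\mapsto s^{p/2}$. Put
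$b^p:=\int|X|^pw^p$. Since $\int|\xi|^pw^p\leq\lambda_2$, the identity in
\eqref{eq:picone} gives
$(p-1)b^p-pb^{p-1}\lambda_2^{1/p}\leq\lambda_2$, and hence
$b\leq3\lambda_2^{1/p}$.

Where $X\neq0$, the convex function $v$ satisfies
\[
|X|^{p-2}\Big(\Delta v+(p-2)\frac{D^2v[X,X]}{|X|^2}\Big)
=\lambda_1-V+(p-1)|X|^p,
\]
so that $q|X|^{2-p}\leq(p-1)\Delta v$. The set $\{X=0\}$ is convex, and
$V=\lambda_1$ in its interior by the equation. Thus $q=0$ almost everywhere
on this set, and we omit it from integrals containing $q$. As $\Delta v$ is
a nonnegative measure,
\begin{equation}\label{eq:hardy}
\int q|X|^{2-p}w^p\leq(p-1)\int w^p\,d(\Delta v)
=p(p-1)\int\xi\cdot X\,w^p\leq3p^2\lambda_2^{2/p}.
\end{equation}

\smallskip\noindent\textbf{Step 3: conclusion.}
For a finite log-concave measure $\mu$ whose support has diameter at most
one, and for Lipschitz $h$, one has
$\inf_a\int|h-a|\,d\mu\leq\frac12\int|\nabla h|\,d\mu$; see \cite{FNT} and
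\cite[Section~6.2]{CH}. In particular,
$\int|h|\,d\mu\leq\int|\nabla h|\,d\mu$ when $\int h\,d\mu=0$. Apply this to
\[
d\mu:=q\,u_1^p\,dx,\qquad h:=\frac{\theta w_+^p-(1-\theta)w_-^p}{u_1^p},
\]
with $\theta\in(0,1)$ chosen so that $h$ has mean zero. By
\eqref{eq:qmass}--\eqref{eq:hardy}, Cauchy--Schwarz, and $q\leq\lambda_2$,
\[
\frac{\lambda_2}{8p}-o(1)\leq p\max_{w=w_\pm}\int q|\xi-X|w^p
\leq p\Big(\frac{2\Gamma+o(1)}p\Big)^{1/2}
\big(3p^2\lambda_2^{1+2/p}\big)^{1/2}.
\]
Letting $\epsilon\downarrow0$ and squaring gives
$\Gamma\geq\lambda_2^{1-2/p}/(384p^5)$.
\end{proof}

\section{Second Eigenfunctions of Low Energy}\label{sec:geometry}

In Sections~\ref{sec:geometry}--\ref{sec:transport} we assume that $p$
exceeds a large absolute constant and that
\begin{equation}\label{eq:low}
D=4,\qquad\lambda_2\leq p^8.
\end{equation}
All error terms refer to $p\to\infty$ and are uniform in $N$, $\Omega$, and
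$V$. We write $\tO(a)$ for a quantity bounded in modulus by $a(\log p)^C$
with $C$ absolute. A quantity is \emph{negligible} if it is $O(p^{-m})$ for
every $m$. We fix the scales
\[
\eta:=\frac{(\log p)^3}p\ \ll\ \kappa:=p^{-1/2}\ \ll\ \rho':=p^{-19/40}
\ \ll\ \rho:=p^{-9/20}\ \ll\ \delta:=p^{-1/5},
\]
and note that $\delta\rho\ll\rho'$ and $\delta\rho^2=o(1/p)$.

\subsection{A bound on the dimension}

The uniformity of our results in $N$ comes from the next lemma. We prove it
by a two-point maximum principle of the kind used in \cite{AC}.

\begin{lemma}\label{lem:dimension}
Under \eqref{eq:low}, $N=O(\log p)$.
\end{lemma}

\begin{proof}
Put $k:=p^{9/(p-1)}$, $a:=2^{-1/(p-1)}/k$, and
$\beta:=\min\{n,p\}/(2p)$. Define $\psi\in C([0,2])$ by $\psi(a)=1$ and
\[
\psi'(r)=k(2-r)^{1/(p-1)}\quad(r<a),\qquad
\psi'(r)=-k(a/r)^\beta\quad(r>a).
\]
Then $0<\psi\leq1$ on $[0,a]$. On $(a,2]$, comparison of derivatives gives
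$\psi\leq(a/r)^\beta=|\psi'|/k$.

Suppose that $\psi(2)>0$, and let $\phi:=\log\psi$. The function
\[
\log u_+(x)+\log u_-(x')-2\phi(|x-x'|/2)
\]
attains its maximum on $\Omega_+\times\Omega_-$. At a maximum point write
$x-x'=2re$, with $|e|=1$ and $0<r<2$. Assume first that $r\neq a$, and
apply the theorem on sums (Section~\ref{app:viscosity}). The two gradients
are $\pm\phi'e$, so the matrix $A$ in \eqref{eq:log} is the same at both
points. The Hessian of $2\phi(|x-x'|/2)$ takes the values $2\phi''$, $0$,
and $2\phi'/r$ on $(e,-e)$, $(\tau,\tau)$, and $(\tau,-\tau)$, for unit
$\tau\perp e$. Adding the two viscosity inequalities and using $V\geq0$, we
get
\begin{equation}\label{eq:twopoint}
\lambda_2\psi^{p-1}\geq
-|\psi'|^{p-2}\Big((p-1)\psi''+\frac nr\min\{\psi',0\}\Big).
\end{equation}
For $r<a$ the right-hand side equals $p^9$. For $r>a$ it equals
$|\psi'|^{p-1}(n-(p-1)\beta)/r\geq p^9\psi^{p-1}/4$. Both cases contradict
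\eqref{eq:low}. If $r=a$, then for every $m$ the parabola
$1+\frac12(r-a)-m(r-a)^2$ lies above $\psi$ near $a$. It can therefore
replace $\psi$ in \eqref{eq:twopoint}, which is impossible for large $m$.

Hence $\psi(2)\leq0$, that is,
\[
1\leq k\int_a^2(a/r)^\beta\,dr\leq k\Big(2-a-\frac\beta6\Big).
\]
Since $k$ and $a$ are $1+O(p^{-1}\log p)$, we obtain
$\beta=O(p^{-1}\log p)$.
\end{proof}

\subsection{The peak sets}

Let $w\in W^{1,p}(\R^N)$ satisfy $\|\nabla w\|_p^p\leq p^9$. Since
$|B_{1/p}|\geq p^{-2N}$, Lemma~\ref{lem:dimension} gives
$L:=|B_{1/p}|^{-1/p}\|\nabla w\|_p\leq1+O(p^{-1}\log^2p)$. By H\"older's
inequality, the average of $w$ over $B_{1/p}(x)$ is $L$-Lipschitz in $x$
and differs from $w(x)$ by at most
$p^{-1}L\int_0^1t^{-N/p}\,dt\leq2L/p$. Consequently,
\begin{equation}\label{eq:morrey}
|w(x)-w(x')|\leq|x-x'|+\eta\qquad\text{whenever }|x-x'|\leq20.
\end{equation}
This applies to $u_\pm$. Define the compact sets
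\[
S_\pm:=\{u_\pm\geq1-\eta\},\qquad K_\pm:=\conv S_\pm,\qquad
K:=\conv(S_+\cup S_-).
\]
The integral of $u_\pm^p$ outside $S_\pm$ is at most $4^N(1-\eta)^p$, which
is negligible. The sets $S_\pm$ need not be small, but they are almost
orthogonal to each other.

\begin{lemma}\label{lem:peaks}
Let $x_\pm,x'_\pm\in S_\pm$ and $\Lambda:=p^{2N+8}$.
\begin{enumerate}
\item[\rm(i)] For every $x$, we have
$u_\pm(x)\leq\big(1+3\eta-\big||x-x_\mp|-2\big|\big)_+$.
\item[\rm(ii)] We have $\big||x_+-x_-|-2\big|\leq4\eta$,
$\diam K\leq2+4\eta$, and $(x_+-x'_+)\cdot(x_--x'_-)=O(\eta)$.
\item[\rm(iii)] If $d:=\dist(x,K)<1-3\eta$, then $x\in\Omega$ and
$V(x)\leq\Lambda(1-3\eta-d)^{-p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:morrey}, $B_{1-2\eta}(x_\pm)\subset\Omega_\pm$. This gives the
bound on $\diam K$. If $a:=u_+(x)>0$, then $\Omega_+$ contains $x$ and all
points at distance less than $a-\eta$ from $x$. The sets $\Omega_\pm$ are
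disjoint and $D=4$, so
\[
1+a-3\eta\leq|x-x_-|\leq3-a+3\eta.
\]
This proves (i) for $u_+$, and the proof for $u_-$ is the same. Taking
$x=x_+$ gives the first assertion of (ii). The last one follows from
\[
2(x_+-x'_+)\cdot(x_--x'_-)
=|x_+-x'_-|^2+|x'_+-x_-|^2-|x_+-x_-|^2-|x'_+-x'_-|^2.
\]

In (iii), $x$ is a convex combination of points within distance $d$ of
$S_+\cup S_-$, so it suffices to treat such a point. Then one of $u_\pm$ is
at least $1-3\eta-d$ on $B_{1/p}(x)$. The claim follows because $V(x)$ is at
most the average of $V$ over this ball, and $\int Vu_\pm^p\leq p^8$.
\end{proof}

\section{Removing the Longitudinal Energy}\label{sec:release}

This section bounds the gap below by the energy of $u$ in a set
$\mathcal R$, and shows that $\mathcal R$ contains the relevant parts of the
lines joining the peak sets.

Let $h_\pm$ be the support functions of $K_\pm$, so that
$h:=\max\{h_+,h_-\}$ is the support function of $K$. Define
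\begin{gather*}
\Theta:=\{\nu\in\mathbb S^{N-1}:|h_+(\nu)-h_-(\nu)|\leq1/5\},\\
P_\nu(x):=1-3\eta-\big(x\cdot\nu-h(\nu)\big)_+,\qquad
P:=\min\Big\{1-3\eta,\inf_{\nu\in\Theta}P_\nu\Big\},\\
F_\pm:=(1-\kappa)\big(1.01-\dist(\cdot,K_\pm)\big)_+,\qquad
G_\pm:=\min\big\{F_\pm,(1-\kappa)\max\{P,0\}\big\},\\
\mathcal R:=\{0<u_+<G_+\}\cup\{0<u_-<G_-\}.
\end{gather*}
The functions $F_\pm$ and $G_\pm$ are $(1-\kappa)$-Lipschitz, and
$(1-\kappa)^p\leq e^{-\sqrt p}$.

\begin{proposition}\label{prop:release}
Under \eqref{eq:low},
$\ \Gamma\geq\frac12\int_{\mathcal R}|\nabla u|^p\,dx-o(1)$.
\end{proposition}

\begin{proof}
Set
\[
U_\pm:=K_\pm+B_{1.01},\qquad U:=\tfrac12(K_++K_-)+B_{1.02}.
\]
Their volumes are at most $5^N$, which is bounded by a power of $p$.

\smallskip\noindent\textbf{Step 1: a smaller convex potential.}
Extend $V$ by $+\infty$ outside $\overline\Omega$, with the convention
$\infty\cdot0=0$. Then $V$ is the supremum of its affine minorants. Let
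$\ell$ be one of them, with $\nabla\ell=a\nu$, $a>0$, and $|\nu|=1$. Choose
$x^*\in K$ with $x^*\cdot\nu=h(\nu)$. Applying Lemma~\ref{lem:peaks}(iii)
at $x^*+(x\cdot\nu-h(\nu))_+\nu$, we find
\begin{equation}\label{eq:affine}
\ell(x)\leq\Lambda P_\nu(x)^{-p}\qquad\text{whenever }P_\nu(x)>0.
\end{equation}
Put $\Lambda':=100\Lambda(1-3\eta)^{-p}\leq e^{4(\log p)^3}$. We
\emph{keep} $\ell$ if $\nu\in\Theta$ or $a\leq\Lambda'$, and let $W$ be the
supremum of $0$ and all the kept minorants. Then $W$ is convex and lower
semicontinuous, and $0\leq W\leq V$. By \eqref{eq:affine},
\begin{equation}\label{eq:W}
W\leq3\Lambda'P^{-p}\qquad\text{on }U_\pm\cap\{P>0\}.
\end{equation}

\smallskip\noindent\textbf{Step 2: test functions on $U_\pm$.}
Let $\widetilde u_\pm:=\max\{G_\pm,\min\{u_\pm,F_\pm\}\}\in
W_0^{1,p}(U_\pm)$. On $S_\pm$ we have $G_\pm\leq u_\pm\leq F_\pm$, so
$\|\widetilde u_\pm\|_p^p\geq1$ up to a negligible error. Almost everywhere
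in $U_\pm$, by \eqref{eq:W},
\[
|\nabla\widetilde u_\pm|^p\leq
|\nabla u_\pm|^p\mathbf1_{\{u_\pm\geq G_\pm\}}+(1-\kappa)^p,
\qquad
W\widetilde u_\pm^p\leq Vu_\pm^p+3\Lambda'(1-\kappa)^p.
\]
Hence the mean of the two Rayleigh quotients
$\mathcal E_W(\widetilde u_\pm)/\|\widetilde u_\pm\|_p^p$ is at most
\[
\lambda_*:=\lambda_2-\frac12\int_{\mathcal R}|\nabla u|^p+o(1).
\]
Choose finite convex functions $0\leq W_j\uparrow W$.
Lemma~\ref{lem:BM} gives $\lambda_{1,p}(U,W_j)\leq\lambda_*$ for all $j$.
By weak compactness and Fatou's lemma, a limit $w\geq0$ of the normalized
ground states satisfies
\[
w\in W_0^{1,p}(U),\qquad\|w\|_p=1,\qquad\mathcal E_W(w)\leq\lambda_*.
\]

\smallskip\noindent\textbf{Step 3: restoring the potential.}
Let $\ell$ be a nonconstant minorant that was not kept, and suppose that
$\ell(x)>0$ and $w(x)>0$. Put $\sigma:=x\cdot\nu-h(\nu)$. Since
$\ell(x^*)\leq\Lambda'/100$ and $a>\Lambda'$, we have $\sigma>-0.01$. Since
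$\nu\notin\Theta$, the support function of $U$ at $\nu$ is at most
$h(\nu)+0.92$. Thus \eqref{eq:morrey} gives
\[
w(x)\leq0.92+\eta-\sigma\leq0.93+\eta-\max\{\sigma,0\}\leq0.95\,P_\nu(x),
\]
and \eqref{eq:affine} yields $\ell(x)w(x)^p\leq\Lambda\,0.95^p$. Constant
minorants are nonpositive. Taking the supremum over all minorants, we obtain
\[
Vw^p\leq Ww^p+\Lambda\,0.95^p\qquad\text{in }U.
\]
In particular $w=0$ almost everywhere outside $\overline\Omega$, so
$w\in W_0^{1,p}(\Omega)$. Therefore
$\lambda_1\leq\mathcal E_V(w)\leq\lambda_*+o(1)$.
\end{proof}

The directions from $S_-$ to $S_+$ stay away from $\Theta$, which gives the
following description of $\mathcal R$.

\begin{lemma}\label{lem:tubes}
Let $x_\pm\in S_\pm$ and $e:=(x_+-x_-)/|x_+-x_-|$. If
$x=x_++\sigma e+O(\rho)$ with $\sigma\geq-2$ and $|\sigma|\geq\delta/2$, and
if $u_+(x)>0$, then $x\in\mathcal R$. The same holds with the indices $+$
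and $-$ interchanged.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:peaks}(ii), every $x'\in S_-$ satisfies
\[
e\cdot(x_+-x')=\frac{|x_+-x_-|^2+|x_+-x'|^2-|x_--x'|^2}{2|x_+-x_-|}
\geq1-O(\eta).
\]
Thus $h_+(e)-h_-(e)\geq1-O(\eta)$. The gradient of $h_+-h_-$ lies in
$K_+-K_-$ almost everywhere, so this function is $(2+4\eta)$-Lipschitz.
Hence $|\nu-e|\geq0.39$ and $\nu\cdot e\leq0.93$ for all $\nu\in\Theta$.
For $\sigma>0$ this gives $P(x)\geq1-0.93|\sigma|-O(\rho)$. The same bound
holds for $-2\leq\sigma<0$, because then $\dist(x,K)=O(\rho)$.

On the other hand, $u_+(x)\leq1-|\sigma|+O(\rho)$ by
Lemma~\ref{lem:peaks}(i), while $F_+(x)\geq1.01-|\sigma|-O(\rho)$. Since
$\kappa\ll\rho\ll\delta$, it follows that $u_+(x)<G_+(x)$.
\end{proof}

\section{A Transport Estimate for the Longitudinal Energy}
\label{sec:transport}

We now bound $\int_{\mathcal R}|\nabla u|^p$ from below. We treat one small
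piece of each peak set, and then sum over pairs of pieces.

\subsection{The optimal profile}

We start with the problem \eqref{eq:gamma}. Put
$Q(Y):=\int_0^2(Y')^2-\frac12Y(2)^2$.

\begin{lemma}\label{lem:profile}
The maximum in \eqref{eq:gamma} is attained by a function
$Y(t)=\max\{1,t\}+\omega(t)$ with $\omega\geq0$, $\omega(1)=0$, and
$Q(\omega)=1$. This function is smooth on $[0,1]$ and on $[1,2]$, and for
some $k>0$,
\begin{equation}\label{eq:ODE}
YY''=-k\ \ (t\neq1),\qquad Y'(0)=0,\qquad2Y'(2)=Y(2),\qquad
Y'(1+)-Y'(1-)=2k.
\end{equation}
Moreover, $\gamma>3/2$.
\end{lemma}

\begin{proof}
If $Y=\max\{1,t\}+\omega$ and $\omega(1)=0$, then $Q(Y)=Q(\omega)-1$ and
$Q(\omega)\geq\frac12\int_0^2(\omega')^2$. Replacing $\omega$ by $|\omega|$
preserves $Q(\omega)$ and does not decrease $Y$. The direct method therefore
gives a maximizer with $\omega\geq0$, and $Q(\omega)=1$ because otherwise
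$\omega$ could be increased. By the Lagrange multiplier rule,
\[
k\int_0^2\frac\zeta Y=\int_0^2Y'\zeta'-\frac12Y(2)\zeta(2)
\qquad\text{whenever }\zeta(1)=0.
\]
Taking $\zeta=\omega$ shows that $k>0$. This identity gives the first three
relations in \eqref{eq:ODE}. The fourth follows by integrating by parts in
$Q(Y)=0$. Finally, $\omega=\frac45|t-1|$ has $Q(\omega)=\frac{24}{25}$, so
\[
\log\gamma\geq\tfrac98\log\tfrac95+\tfrac79\log\tfrac{14}5-1
>0.46>\log\tfrac32.\qedhere
\]
\end{proof}

We fix this maximizer and set $\omega(t):=\omega(2)$ for $t>2$.

\subsection{One pair of small pieces}

The next estimate uses derivatives only in directions close to those joining
the two pieces. This restriction will allow us to add the contributions of
different pairs.

\begin{proposition}\label{prop:pair}
Let $Z_\pm\subset S_\pm$ be compact sets of diameter at most $\rho$, with
$m_\pm:=\int_{Z_\pm}u_\pm^p\geq e^{-(\log p)^3}$. Let $\Sigma$ be the set
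of unit vectors within distance $\rho'/10$ of $\frac12(Z_+-Z_-)$, and put
$f:=\mathbf1_{\mathcal R}\sup_{\tau\in\Sigma}|\nabla u\cdot\tau|$. Then,
uniformly in $Z_\pm$,
\[
\int f^p\,dx\geq(2-o(1))\,p\,\gamma^n\sqrt{m_+m_-}.
\]
\end{proposition}

\begin{proof}
Choose $x_\pm\in Z_\pm$ and coordinates $(t,y)\in\R\times\R^n$ in which
$x_\pm=(\pm\frac12|x_+-x_-|,0)$. By Lemma~\ref{lem:peaks}(ii),
\begin{equation}\label{eq:flat}
t=\pm1+O(\rho^2)\quad\text{and}\quad|y|\leq\rho\qquad\text{on }Z_\pm.
\end{equation}

\smallskip\noindent\textbf{Step 1: the heights of the peaks.}
Let $M_\pm(y):=\int\mathbf1_{Z_\pm}u_\pm^p(t,y)\,dt$, so that
$M_\pm\leq e^{3(\log p)^3}$. Define
\[
E_\pm:=\Big\{y:\ M_\pm(y)\geq e^{-(\log p)^4},\
\int|\partial_tu_\pm(t,y)|^p\,dt\leq e^{(\log p)^4}\Big\}.
\]
By \eqref{eq:low} and Markov's inequality,
$\int_{E_\pm}M_\pm=(1-o(1))m_\pm$. Let $\mu_\pm$ be the probability density
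proportional to $M_\pm\mathbf1_{E_\pm}$. Then $\log\mu_\pm=\tO(1)$ on
$E_\pm$.

For $y\in E_\pm$, put
$d_\pm(y):=u_\pm(\pm1-\delta,y)+u_\pm(\pm1+\delta,y)$. Both terms are
positive by \eqref{eq:morrey}. If $|t-t'|\leq2\delta$, H\"older's inequality
and the concavity of $a\mapsto a^{1-1/p}$ give
\[
|u_\pm(t,y)-u_\pm(t',y)|\leq e^{(\log p)^4/p}|t-t'|^{1-1/p}
\leq|t-t'|+\tO(\delta/p).
\]
Use this with $t'=\pm1-\delta$ and $t'=\pm1+\delta$. Between these two
points we obtain $u_\pm(t,y)\leq H-|t-t_*|$ for some $t_*$, where
$H=\frac12d_\pm(y)+\delta+o(1/p)$. Thus
$M_\pm(y)\leq\frac2{p+1}H^{p+1}$. Since $H\geq1+\log H$,
\begin{equation}\label{eq:height}
d_\pm(y)\geq2-2\delta+\frac2p\log\Big(\frac p2\,m_\pm\mu_\pm(y)\Big)-o(1/p).
\end{equation}

\smallskip\noindent\textbf{Step 2: the curves.}
Let $g$ be the standard Gaussian density on $\R^n$, and let $\E$ denote
integration against $g(z)\,dz$. Let $T_\pm$ be the Brenier map from $g$ to
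$\mu_\pm$ (Section~\ref{app:transport}), and set
\[
T_*(z):=-T_-(-z),\qquad R:=\tfrac12(T_++T_*).
\]
All these maps are gradients of convex functions and are bounded by $\rho$.
For $i\in\{+,-,*\}$ put
\[
s_i(z):=(\det DT_i(z))^{1/n},\qquad\bar s_i:=\exp\E\log s_i,\qquad
s:=\sqrt{\bar s_+\bar s_-}.
\]
Then $\bar s_*=\bar s_-$. The Monge--Amp\`ere equation reads
$s_\pm^n=g/\mu_\pm(T_\pm)$, so
\begin{equation}\label{eq:entropy}
2n\log s=2\E\log g-\E\log\mu_+(T_+)-\E\log\mu_-(T_-).
\end{equation}
By Lemma~\ref{lem:cov}, both $\Cov(T_+,T_-)$ and $\Cov(T_+,T_*)$ are at
least $ns^2$. Since $\E T_*=-\E T_-$, adding them gives
\begin{equation}\label{eq:corr}
\E[T_+\cdot T_-+T_+\cdot T_*]\geq2ns^2.
\end{equation}
Moreover, Lemma~\ref{lem:peaks}(ii) and \eqref{eq:flat} give
$(T_+(z)-T_+(z'))\cdot(T_-(z)-T_-(z'))=O(\eta)$. Hence
$\Cov(T_+,T_-)=O(\eta)$ and $s=\tO(p^{-1/2})$.

For almost every $z$, define an inner curve and two outer curves by
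\begin{align*}
c_0(\sigma)&:=\Big((1-\delta)\sigma,\
\tfrac{1+\sigma}2T_+(z)+\tfrac{1-\sigma}2T_-(z)+s\,\omega(|\sigma|)z\Big),
&&|\sigma|\leq1,\\
c_+(\sigma)&:=\big(\sigma+\delta,\ T_+(z)+(\sigma-1)R(z)+s\,\omega(\sigma)z\big),
&&\sigma\geq1,\\
c_-(\sigma)&:=-\big(\sigma+\delta,\ T_*(z)+(\sigma-1)R(z)+s\,\omega(\sigma)z\big),
&&\sigma\geq1.
\end{align*}
Suppose $|z|\leq\log p$, so that $s|z|=o(\rho')$. Stop $c_\pm$ at the first
parameter $\sigma_\pm$ at which $u_\pm$ vanishes. By \eqref{eq:morrey} and
Lemma~\ref{lem:peaks}(i), $\sigma_\pm=2+O(\delta)$.

The three curves stay within $O(\rho)$ of the $t$-axis and satisfy
$|t\pm1|\geq\delta$. By Lemma~\ref{lem:tubes}, all their points with
$u\neq0$ belong to $\mathcal R$. By \eqref{eq:flat}, the vectors
$(1,\frac12(T_+-T_-))$ and $(1,R)$ lie within $O(\rho^2)$ of
$\frac12(Z_+-Z_-)$. Up to sign, the unit tangents differ from these vectors
by $O(\delta\rho+s|z|)=o(\rho')$, and so belong to $\Sigma$. The function
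$u$ is locally Lipschitz in $\Omega$ and $C^1$ where $u\neq0$. Integrating
along the curves, we get
\begin{equation}\label{eq:drop}
\mathcal D(z):=u(c_0(1))-u(c_0(-1))+u_+(c_+(1))+u_-(c_-(1))
\leq\sum_{i\in\{0,+,-\}}\int f(c_i)|c_i'|\,d\sigma.
\end{equation}
The quantity $\mathcal D$ is defined for almost all $z\in\R^n$. As $g$ is
even, $\E\mathcal D=\E d_+(T_+)+\E d_-(T_-)$. Thus \eqref{eq:height} and
\eqref{eq:entropy} give
\begin{equation}\label{eq:meandrop}
\E\mathcal D\geq4-4\delta+\frac4p
\Big(\log\big(\tfrac p2\sqrt{m_+m_-}\big)+\E\log g-n\log s\Big)-o(1/p).
\end{equation}

\smallskip\noindent\textbf{Step 3: lengths.}
Let $|z|\leq\log p$. The endpoints $c_\pm(\sigma_\pm)$ lie in
$\overline\Omega$, so their distance is at most $4$. Their $y$-components
differ by $4R+2s\omega(2)z+O(\delta\rho)$. Hence
\[
\sigma_++\sigma_-+2\delta\leq4-\tfrac12|2R+s\omega(2)z|^2+O(\delta\rho^2).
\]
Using $\sqrt{a^2+b^2}\leq a+b^2/(2a)$, we conclude that the total length of
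the three curves is at most $4-4\delta+\Xi(z)+o(1/p)$, where
\[
\Xi:=\frac12\int_{-1}^1
\Big|\frac{T_+-T_-}2+s\operatorname{sgn}(\sigma)\omega'(|\sigma|)z\Big|^2d\sigma
+\int_1^2|R+s\omega'(\sigma)z|^2d\sigma-\frac12|2R+s\omega(2)z|^2.
\]
The terms linear in $\omega$ cancel, because $\omega(1)=0$. What remains is
\[
\Xi=\tfrac14|T_+-T_-|^2-\tfrac14|T_++T_*|^2+s^2|z|^2Q(\omega).
\]
Since $\E|T_*|^2=\E|T_-|^2$ and $Q(\omega)=1$, \eqref{eq:corr} yields
\begin{equation}\label{eq:length}
\E\,\Xi\leq0.
\end{equation}

\smallskip\noindent\textbf{Step 4: Jacobians.}
For fixed $\sigma$, the $y$-component of $c_i$ is, up to sign, the gradient
of a convex function of $z$. By Minkowski's determinant inequality, its
Jacobian has modulus at least $J_i(\sigma,z)$, where
\begin{align*}
J_0^{1/n}&:=\tfrac{1+\sigma}2s_++\tfrac{1-\sigma}2s_-+s\,\omega(|\sigma|),\\
J_+^{1/n}&:=s_++\tfrac{\sigma-1}2(s_++s_*)+s\,\omega(\sigma),\qquad
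J_-^{1/n}:=s_*+\tfrac{\sigma-1}2(s_++s_*)+s\,\omega(\sigma).
\end{align*}
The three families occupy disjoint ranges of $t$, so \eqref{eq:area} gives
\begin{equation}\label{eq:volume}
\sum_i\iint f(c_i)^pJ_i\,d\sigma\,dz\leq\frac1{1-\delta}\int f^p\,dx.
\end{equation}
The function $(a_j)\mapsto\log\sum_je^{a_j}$ is convex. By Jensen's
inequality, $\E\log J_i$ does not increase when each $s_j$ is replaced by
$\bar s_j$. After this replacement, pair $J_0(\sigma)$ with $J_0(-\sigma)$,
and $J_+(\sigma)$ with $J_-(\sigma)$. Since
$(a+c)(b+c)\geq(\sqrt{ab}+c)^2$ for $a,b,c\geq0$, the arithmetic--geometric
mean inequality shows that each pair has product at least
$(sY(|\sigma|))^{2n}$. Therefore
\begin{equation}\label{eq:jacobian}
\E\Big[\int_{-1}^1\log J_0\,d\sigma+\int_1^2\log(J_+J_-)\,d\sigma\Big]
\geq4n\log s+4n\log\gamma.
\end{equation}

\smallskip\noindent\textbf{Step 5: conclusion.}
Put $e_0:=\frac p2\gamma^n\sqrt{m_+m_-}$ and $\theta_i:=e_0g/J_i$. For
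$|\sigma|\leq3$, the Monge--Amp\`ere equation gives
$\log\theta_i=\tO(1+|z|^2)$. For $|z|\leq\log p$, Young's inequality
therefore yields
\[
f\leq\frac{f^p}{p\theta_i}+\frac{p-1}p\theta_i^{1/(p-1)}
=\frac{f^p}{p\theta_i}+1+\frac{\log\theta_i-1}p+\tO(p^{-2}).
\]
Insert this in \eqref{eq:drop}, and use Step~3 together with
$|c_i'|=1+O(\delta)$ and $\sigma_\pm=2+O(\delta)$. We obtain
\begin{align*}
\mathcal D\leq{}&4-4\delta+\Xi
+\frac1p\Big(\int_{-1}^1\log\theta_0\,d\sigma
+\int_1^2\log(\theta_+\theta_-)\,d\sigma-4\Big)\\
&+\frac{1+o(1)}{p\,e_0\,g}\sum_i\int f(c_i)^pJ_i\,d\sigma+o(1/p).
\end{align*}
Integrate against $g$ over $\{|z|\leq\log p\}$. The functions $\mathcal D$,
$\Xi$, and $\log\theta_i$ are $\tO(1+|z|^2)$. Since $n=O(\log p)$, their
Gaussian integrals over $\{|z|>\log p\}$ are negligible. By
\eqref{eq:length}--\eqref{eq:jacobian},
\[
\E\mathcal D\leq4-4\delta
+\frac4p\big(\log e_0+\E\log g-n\log s-n\log\gamma-1\big)
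+\frac{1+o(1)}{p\,e_0}\int f^p+o(1/p).
\]
Comparison with \eqref{eq:meandrop} gives $\int f^p\geq(4-o(1))e_0$, as
claimed.
\end{proof}

\subsection{Summation over pairs}

Because the peak sets are almost orthogonal, different pairs of pieces
determine different directions.

\begin{proposition}\label{prop:energy}
Under \eqref{eq:low},
$\ \int_{\mathcal R}|\nabla u|^p\,dx\geq(2-o(1))\,p\,\gamma^n$.
\end{proposition}

\begin{proof}
Take a grid of cubes of diameter $\rho$, and remove the points at distance
less than $\rho'$ from the faces. A random translate of the grid removes a
given point with probability at most $2N^{3/2}\rho'/\rho=o(1)$. Hence some
translate removes only $o(1)$ of each measure $u_\pm^p\,dx$. Intersect the
remaining cubes with $S_\pm$; this gives at most $p^N$ pieces of each set.
Discard the pieces of mass less than $e^{-(\log p)^3}$. For each sign, the
masses $m_\pm$ of the retained pieces add up to $1-o(1)$.

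Let $(x_+,x_-)$ and $(x'_+,x'_-)$ come from different pairs of pieces. By
Lemma~\ref{lem:peaks}(ii),
\[
|(x_+-x_-)-(x'_+-x'_-)|^2=|x_+-x'_+|^2+|x_--x'_-|^2+O(\eta)
\in[3\rho'^2,9].
\]
So the sets $\Sigma\cup(-\Sigma)$ of different pairs are at distance at
least $\rho'/2$ from each other. At a point where $\nabla u\neq0$, at most
one of them comes closer than $\rho'/4$ to $\nabla u/|\nabla u|$. For all
the other pairs, $f\leq(1-\rho'^2/32)|\nabla u|$. Since
$p^{2N}(1-\rho'^2/32)^p=o(1)$, we get
$\sum f^p\leq(1+o(1))\mathbf1_{\mathcal R}|\nabla u|^p$, where the sum is
over all pairs. The result now follows from Proposition~\ref{prop:pair} and
\[
\sum\sqrt{m_+m_-}\geq\sum m_+m_-=1-o(1).\qedhere
\]
\end{proof}

\section{The Ball and the Proofs of the Main Results}\label{sec:ball}

We show that the constant $\gamma^{N-1}$ cannot be improved, and then
assemble the estimates.

\begin{proposition}\label{prop:ball}
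For fixed $N\geq2$, the ball $B_2\subset\R^N$ of radius $2$ satisfies
$\lambda_{2,p}(B_2,0)\leq(1+o(1))\,p\,\gamma^{N-1}$ as $p\to\infty$.
\end{proposition}

\begin{proof}
Write $n=N-1$, $x=(t,y)$, and $r=|x|$. A function supported in the half ball
$B_2\cap\{t>0\}$ and its reflection span a plane whose unit sphere has genus
two. It therefore suffices to bound one Rayleigh quotient on the half ball.

Let $Y_0$ and $Y_1$ be the restrictions of $Y$ to $[0,1]$ and $[1,2]$,
continued slightly across $1$ as solutions of $YY''=-k$. Set
\[
a_0:=\frac{Y_0'}{Y_0},\qquad a_1(r):=\frac1r-\frac{Y_1'(r)}{Y_1(r)}.
\]
By \eqref{eq:ODE}, $a_0(0)=a_1(2)=0$ and $a_0'<0$. The function $rY_1'-Y_1$
decreases and vanishes at $2$, so $Y_1'/Y_1\geq1/r$. Hence
$a_1'=(k+(Y_1')^2)/Y_1^2-r^{-2}>0$. With $\epsilon:=p^{-1/3}$ and
$\chi(y):=\min\{|y|^2,\epsilon^2\}$, define
\[
w_0:=t+\frac\chi2a_0(t)-\frac np\int_0^t\log Y_0,\qquad
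w_1:=2-r+\frac\chi2a_1(r)-\frac np\int_r^2\log Y_1.
\]
Here $a_i$ and $\log Y_i$ are extended smoothly to $[0,2]$. The function
$w:=(\min\{w_0,w_1\})_+$ vanishes on the boundary of the half ball. The
minimum equals $w_0$ only where $t\leq1+O(\epsilon^2)$, and equals $w_1$
only where $r\geq1-O(\epsilon^2)$, so the choice of extensions plays no
role.

For $|y|>\epsilon$, the signs of $a_0'$ and $a_1'$ give
$|\nabla w|\leq1-c\epsilon^2$ with $c>0$. The energy of this region is thus
smaller than any power of $1/p$. For $|y|<\epsilon$, expand
$r=t+|y|^2/(2t)+O(|y|^4)$ in $w_1$. Where $w=w_i$, we find
\[
|\nabla w|^2=1+\frac{Y_i''(t)}{Y_i(t)}|y|^2-\frac{2n}p\log Y_i(t)+o(1/p).
\]
Since $Y_i''/Y_i=-k/Y_i^2$, integration in $y$ and then in $t$ gives
\[
\int|\nabla w|^p\leq(2+o(1))\Big(\frac{2\pi}{pk}\Big)^{n/2}.
\]
For $|y|<\epsilon$ and $|t-1|\leq p^{-1/2}$, the last relation in
\eqref{eq:ODE} and the definition of $\gamma$ give
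\[
w=1-\frac k2|y|^2-\frac np\log\gamma-|t-t_*(y)|+o(1/p),
\qquad t_*(y)=1+O(\epsilon^2).
\]
Therefore
$\int w^p\geq(1-o(1))\frac2p\gamma^{-n}(2\pi/(pk))^{n/2}$. Dividing the two
estimates proves the proposition.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:asymptotics}}]
The case $N=1$ follows from \eqref{eq:sharp} and its equality case. Let
$N\geq2$, let $p$ be large, and normalize $D=4$ and $\min V=0$. If
$\lambda_2>p^8$, Theorem~\ref{thm:high} gives
$\Gamma\geq p^{3-16/p}/6144\geq p^2$. If $\lambda_2\leq p^8$,
Propositions~\ref{prop:release} and~\ref{prop:energy} give
$\Gamma\geq(1-o(1))p\gamma^{N-1}$, uniformly in $N$, $\Omega$, and $V$.
Multiplying by $D^p=4^p$ proves (i). Part (ii) follows from (i),
Proposition~\ref{prop:ball}, and
\[
\G^*_{p,N}\leq\G_{p,N}\leq\Gamma_p(B,0)\leq4^p\lambda_{2,p}(B_2,0).\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sharp}}]
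Since $\gamma>3/2$ and $\G_{p,1}\sim p\,4^p$,
Theorem~\ref{thm:asymptotics}(i) provides an absolute $p_0$ such that
$\G^*_{p,N}\geq\frac32\G_{p,1}$ for all $p\geq p_0$ and $N\geq2$. The case
$N=1$ is \cite[Theorem~1.1]{CH}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:all}}]
By Theorem~\ref{thm:sharp} we may assume $p\leq p_0$. Then (i) follows from
\eqref{eq:known}. For (ii), let $w\in W_0^{1,p}(\Omega)$ with $\|w\|_p=1$,
and let $x_0\in\Omega$. Integrating $\operatorname{div}((x-x_0)|w|^p)$ gives
$N\leq pD\|\nabla w\|_p$. Thus $\lambda_{2,p}-\min V\geq(N/(pD))^p$, and
Theorem~\ref{thm:high} yields
\[
\G^*_{p,N}\geq\frac{(N/p)^{p-2}}{384\,p^5}.
\]
The right-hand side tends to infinity with $N$, uniformly for
$p\in[p_1,p_0]$.
\end{proof}

\section{Appendix: Viscosity and Transport Tools}

\subsection{A Brunn--Minkowski inequality with a potential}
\label{app:viscosity}

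Let $p>2$. Continuous weak solutions of \eqref{eq:problem} are viscosity
solutions; see \cite{JJ}. Hence, where an eigenfunction is positive, its
logarithm $f$ is a viscosity solution of
\begin{equation}\label{eq:log}
\tr\big(A(\nabla f)D^2f\big)+(p-1)|\nabla f|^p+\lambda-V=0.
\end{equation}
Here $A(\xi):=|\xi|^{p-2}I+(p-2)|\xi|^{p-4}\xi\otimes\xi$ is continuous and
nonnegative. We use the theorem on sums \cite[Theorem~3.2]{CIL} in the
following form. Suppose the $f_i$ are continuous, $\Phi$ is $C^2$, and
$\sum_if_i(x_i)-\Phi$ has a local maximum. Then for each $\epsilon>0$ there
are matrices $X_i$ such that $(\nabla_{x_i}\Phi,X_i)$ lies in the closed
superjet of $f_i$ at that point and
$\operatorname{diag}(X_i)\leq D^2\Phi+\epsilon(D^2\Phi)^2$.

The next inequality is due to Brascamp and Lieb \cite{BL} for $p=2$, and to
Colesanti, Cuoghi, and Salani \cite{CCS} for zero potential. We include the
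usual viscosity argument (compare \cite{CF}), which allows a convex
potential.

\begin{lemma}\label{lem:BM}
Let $p>2$, let $W:\R^N\to\R$ be convex, and let $U_+,U_-,U$ be bounded
convex domains with $\frac12(\overline{U_+}+\overline{U_-})\subset U$. Then
\[
2\lambda_{1,p}(U,W)\leq\lambda_{1,p}(U_+,W)+\lambda_{1,p}(U_-,W).
\]
\end{lemma}

\begin{proof}
Let $f_+,f_-,f$ be the logarithms of the three ground states, and let
$U'\subset U$ be a compact neighborhood of
$\frac12(\overline{U_+}+\overline{U_-})$. Maximize
\[
f_+(x)+f_-(x')-2f(z)-j\Big|z-\frac{x+x'}2\Big|^2
\]
over $U_+\times U_-\times U'$. At the maximum points,
$z-\frac12(x+x')\to0$ as $j\to\infty$, so these points are interior for
large $j$. The theorem on sums gives superjets $(\xi,X_\pm)$ of $f_\pm$ and
a subjet $(\xi,X)$ of $f$ with the same $\xi$. The Hessian of the penalty
annihilates the vectors $(\tau,\tau,\tau)$, so $X_++X_-\leq2X$. By
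\eqref{eq:log} and the convexity of $W$,
\[
\lambda_{1,p}(U_+,W)+\lambda_{1,p}(U_-,W)-2\lambda_{1,p}(U,W)
\geq2W\Big(\frac{x+x'}2\Big)-2W(z).
\]
The right-hand side tends to zero as $j\to\infty$.
\end{proof}

\subsection{Brenier maps from the Gaussian}\label{app:transport}

Let $g$ be the standard Gaussian density on $\R^n$. For each compactly
supported probability density $\mu$, there is a convex function whose
gradient $T$ pushes $g$ forward to $\mu$ \cite{Br}. We write $DT$ for its
Alexandrov derivative. By \cite[Section~4]{Mc}, $g=\mu(T)\det DT$ almost
everywhere, and the gradient $T$ of any convex function on $\R^n$ satisfies
\begin{equation}\label{eq:area}
\int F(T(z))\det DT(z)\,dz\leq\int F(y)\,dy
\qquad\text{for all Borel }F\geq0.
\end{equation}

The following lemma is a variant of Fathi's symmetrized Talagrand inequality
\cite{Fa}. That inequality concerns the optimal coupling of two measures,
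whereas we need their coupling through a common Gaussian variable.

\begin{lemma}\label{lem:cov}
Let $T_1,T_2$ be bounded gradients of convex functions on $\R^n$. Suppose
that $\log\det DT_i\in L^1(g)$, and put
$\bar s_i:=\exp(\frac1n\E\log\det DT_i)$. Then
\[
\Cov(T_1,T_2):=\E[T_1\cdot T_2]-\E T_1\cdot\E T_2\geq n\,\bar s_1\bar s_2.
\]
\end{lemma}

\begin{proof}
Let $\mathsf P_t$ be the Ornstein--Uhlenbeck semigroup. Differentiating
$\E[\mathsf P_tT_1\cdot\mathsf P_tT_2]$ in $t$ gives
\[
\Cov(T_1,T_2)=2\int_0^\infty
\E\tr\big(D\mathsf P_tT_1\,D\mathsf P_tT_2\big)\,dt.
\]
The singular part of the Hessian of a convex function is nonnegative, so
$D\mathsf P_tT_i\geq e^{-t}\mathsf P_t(DT_i)$. For nonnegative symmetric
matrices, $\tr(M_1M_2)\geq n(\det M_1\det M_2)^{1/n}$. By the concavity of
$\log\det$ and Jensen's inequality, the integrand is therefore at least
\[
ne^{-2t}\,\E\exp\Big(\frac1n\mathsf P_t
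\big(\log\det DT_1+\log\det DT_2\big)\Big)
\geq ne^{-2t}\,\bar s_1\bar s_2.
\]
Integration in $t$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABF} V.~Amato, D.~Bucur, and I.~Fragal\`a,
\emph{The geometric size of the fundamental gap}, arXiv:2407.01341.

\bibitem{AC} B.~Andrews and J.~Clutterbuck,
\emph{Proof of the fundamental gap conjecture},
J. Amer. Math. Soc. \textbf{24} (2011), 899--916.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb,
\emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler
theorems, including inequalities for log concave functions, and with an
application to the diffusion equation},
J. Funct. Anal. \textbf{22} (1976), 366--389.

\bibitem{Br} Y.~Brenier,
\emph{Polar factorization and monotone rearrangement of vector-valued
functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem{Ch} R.~Chen,
\emph{Two-point estimates for the logarithmic $p$-flux of the first
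Dirichlet $p$-eigenfunction}, arXiv:2608.29195.

\bibitem{CH} R.~Chen and D.~Hauer,
\emph{Fundamental gaps for the Dirichlet $p$-Laplacian on convex domains},
arXiv:2608.13443.

\bibitem{CCS} A.~Colesanti, P.~Cuoghi, and P.~Salani,
\emph{Brunn--Minkowski inequalities for two functionals involving the
$p$-Laplace operator}, Appl. Anal. \textbf{85} (2006), 45--66.

\bibitem{CIL} M.~G. Crandall, H.~Ishii, and P.-L. Lions,
\emph{User's guide to viscosity solutions of second order partial
differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{CF} G.~Crasta and I.~Fragal\`a,
\emph{The Brunn--Minkowski inequality for the principal eigenvalue of fully
nonlinear homogeneous elliptic operators},
Adv. Math. \textbf{359} (2020), 106855.

\bibitem{CR} M.~Cuesta and H.~Ramos Quoirin,
\emph{A weighted eigenvalue problem for the $p$-Laplacian plus a potential},
NoDEA Nonlinear Differential Equations Appl. \textbf{16} (2009), 469--491.

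\bibitem{Fa} M.~Fathi,
\emph{A sharp symmetrized form of Talagrand's transport-entropy inequality
for the Gaussian measure}, Electron. Commun. Probab. \textbf{23} (2018);
arXiv:1806.06389.

\bibitem{FNT} V.~Ferone, C.~Nitsch, and C.~Trombetti,
\emph{A remark on optimal weighted Poincar\'e inequalities for convex
domains}, Rend. Lincei Mat. Appl. \textbf{23} (2012), 467--475.

\bibitem{JJ} V.~Julin and P.~Juutinen,
\emph{A new proof for the equivalence of weak and viscosity solutions for
the $p$-Laplace equation},
Comm. Partial Differential Equations \textbf{37} (2012), 934--946.

\bibitem{JL} P.~Juutinen and P.~Lindqvist,
\emph{On the higher eigenvalues for the $\infty$-eigenvalue problem},
Calc. Var. Partial Differential Equations \textbf{23} (2005), 169--192.

\bibitem{La} R.~Lavine,
\emph{The eigenvalue gap for one-dimensional convex potentials},
Proc. Amer. Math. Soc. \textbf{121} (1994), 815--821.

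\bibitem{Mc} R.~J. McCann,
\emph{A convexity principle for interacting gases},
Adv. Math. \textbf{128} (1997), 153--179.

\bibitem{To} P.~Tolksdorf,
\emph{Regularity for a more general class of quasilinear elliptic
equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem{YZ1} N.~Yessirkegenov and A.~Zhangirbayev,
\emph{Stability of the $L^p$-Poincar\'e inequality for the Lebesgue measure
and Gaussian probability measure with explicit geometric dependence and
applications to spectral gaps}, arXiv:2602.05968.

\bibitem{YZ2} N.~Yessirkegenov and A.~Zhangirbayev,
\emph{Explicit sharp gradient stability of the $L^p$-Poincar\'e inequality
and fundamental gaps for the Dirichlet $p$-Laplacian operator},
arXiv:2610.27281.

\end{thebibliography}

\end{document}
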